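\documentclass{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title[Sharpness of the mass threshold]{Sharpness of the mass threshold for nonlinear Schr\"odinger equations of derivative type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the mass critical equation
\[
i\del_tu+\del_x^2u+i|u|^2\del_xu+b|u|^4u=0,\qquad b>-3/16,
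\]
Hayashi found a mass $M^*(b)$ below which the $H^1(\R)$-norm of a solution is bounded for all time in terms of that of its data, and he conjectured that this value is sharp. In the integrable case $b=0$ such an a priori bound is now known for every mass. We prove that for every $b\neq0$ it fails immediately above $M^*(b)$: there is a sequence of solutions, with data bounded in $H^1(\R)$ and mass as close to $M^*(b)$ as we wish, whose entire mass is carried to arbitrarily high frequencies. This includes the defocusing range $b<0$, where all solitons are stable. The growth is produced by a soliton and a cloud of radiation which accelerate each other.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Setting of the problem}
This paper is concerned with a priori bounds for the equation
\begin{equation}\label{eq}
\cR(u):=i\del_tu+\del_x^2u+i|u|^2\del_xu+b|u|^4u=0,\qquad (t,x)\in\R\times\R .
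\end{equation}
It is invariant under the $L^2$-preserving scaling $u\mapsto\lambda^{1/2}u(\lambda^2t,\lambda x)$. With $(f,g)=\re\int f\bar g$, it reads $i\del_tu=E'(u)$, and it conserves
\begin{gather*}
E(u)=\tfrac12\|\del_xu\|_{L^2}^2-\tfrac14(i|u|^2\del_xu,u)-\tfrac b6\|u\|_{L^6}^6,\\
M(u)=\|u\|_{L^2}^2,\qquad P(u)=(i\del_xu,u).
\end{gather*}
The Cauchy problem is locally well-posed in $H^1(\R)$, and a solution continues as long as its $H^1$-norm stays bounded \cite{Oz96}. For $b=0$ the equation is gauge equivalent to the integrable derivative nonlinear Schr\"odinger equation.

\subsection{Solitons and the mass threshold}
Let $\gamma:=1+\frac{16}3b>0$. The following facts are taken from \cite[Section 2]{H21}. There are solitons $e^{i\omega t}\phi_{\omega,c}(x-ct)$ for $-2\sqrt\omega<c\le2\sqrt\omega$, and $\phi_{\omega,c}$ is a critical point of $S_{\omega,c}=E+\frac\omega2M+\frac c2P$. If $\kappa^2:=\omega-c^2/4>0$, then
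\begin{equation}\label{sol}
\phi_{\omega,c}=\sqrt\rho\,\exp\Bigl(\frac{ic}2x-\frac i4\int_{-\infty}^x\rho\Bigr),\qquad
\rho=\frac{8\kappa^2}{\sqrt{c^2+4\gamma\kappa^2}\cosh2\kappa x-c},
\end{equation}
and therefore
\begin{equation}\label{mom}
P(\phi_{\omega,c})=-\tfrac c2M(\phi_{\omega,c})+\tfrac14\|\phi_{\omega,c}\|_{L^4}^4 .
\end{equation}
The functions $M(\phi_{1,2s})$ and $P(\phi_{1,2s})$ are continuous in $s\in(-1,1]$. The second one is positive on $(-1,\bar s)$, where $\bar s=1$ if $b\le0$, and $\bar s\in(0,1)$ is its unique zero if $b>0$. Set
\[
M^*(b):=M(\phi_{1,2\bar s})+P(\phi_{1,2\bar s}).
\]
For $b\le0$ this equals $4\pi\gamma^{-3/2}$.

Extending Wu's $4\pi$-theorem \cite{Wu15}, Hayashi \cite[Theorem 1.4]{H21} proved that solutions with $M(u_0)<M^*(b)$ are global and satisfy
\begin{equation}\label{apriori}
\sup_t\|u(t)\|_{H^1}\le C(\|u_0\|_{H^1}).
\end{equation}
He conjectured that this mass condition is sharp.

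For $b=0$ this turned out to be false. Bahouri and Perelman \cite{BP22} proved global well-posedness for every mass. Harrop-Griffiths, Killip and Vi\c san \cite{HKV23} showed that \eqref{apriori} holds for every mass, and that the orbits of a bounded $L^2$-equicontinuous set remain equicontinuous. Both works rest on integrability.

For $b>0$ the soliton $\phi_{1,2\bar s}$ has mass $M^*$, zero energy and zero momentum. It is unstable \cite{FH22} (see also \cite{K23}), so it is a natural source of growth. For $b<0$ there is no such candidate. All solitons are stable \cite{H22}, their masses stay away from $M^*$, and no function of mass $M^*$ has $E=P=0$ \cite[Theorem 1.7]{H21}. To our knowledge it was not known whether \eqref{apriori} can fail for $b<0$ at any mass.

\subsection{Main results}
Our first result shows that \eqref{apriori} fails just above $M^*$ whenever the quintic term is present, whatever its sign.

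\begin{theorem}\label{thm:main}
Let $b>-3/16$, $b\ne0$, and $m>M^*(b)$. There exist solutions $u_n\in C([0,T_n],H^1(\R))$ of \eqref{eq} such that
\[
\sup_n\|u_n(0)\|_{H^1}<\infty,\qquad 0<\lim_{n\to\infty}M(u_n)<m,
\]
and
\[
\lim_{n\to\infty}\int_{|\xi|\le R}|\widehat{u_n}(T_n,\xi)|^2\,d\xi=0\quad\text{for every }R>0 .
\]
In particular $\|u_n(T_n)\|_{H^\sigma}\to\infty$ for every $\sigma\in(0,1]$.
\end{theorem}

Let $m_{\rm u}(b)$ be the supremum of those $m$ for which \eqref{apriori} holds, with a nondecreasing function $C$, for all solutions of mass at most $m$. This number is now determined for every $b$.

\begin{corollary}\label{cor}
We have $m_{\rm u}(b)=\infty$ if $b\le-3/16$ or $b=0$, and $m_{\rm u}(b)=M^*(b)$ otherwise.
\end{corollary}

Thus $m_{\rm u}(b)\to4\pi$ as $b\to0$ from either side, although $m_{\rm u}(0)=\infty$. The large data bounds of \cite{BP22,HKV23} are destroyed by an arbitrarily small \emph{defocusing} perturbation.

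\begin{remark}
Conjecture 1.11 of \cite{H21} formulates sharpness as the existence of a single unbounded solution with mass just above $M^*$. We prove sharpness of the a priori estimate \eqref{apriori}, which is a weaker assertion. Our method does not decide whether a single solution can be unbounded.
\end{remark}

Theorem \ref{thm:main} follows from a precise description of the growing solutions.

\begin{theorem}\label{thm:precise}
Let $b>-3/16$, $b\neq0$. For all but countably many $s\in(0,\bar s)$ the following holds with $\phi=\phi_{s^{-2},2}$. There are $y_0\in\R$ and functions $\Psi_a\in H^1(\R)$ with
\[
\|\Psi_a\|_{L^2}^2\to P(\phi),\qquad\|\Psi_a'\|_{L^2}\to0\qquad\text{as }a\downarrow0,
\]
which have the following property. Given $K>1$, put
\begin{equation}\label{param}
\lambda(t)=(1-2at)^{-1/2},\qquad X(t)=-\frac2{a\lambda(t)},\qquad T=\frac{1-K^{-2}}{2a},
\end{equation}
so that $\lambda(T)=K$. For small $a>0$ there are a solution $u_a\in C([0,T],H^1(\R))$ of \eqref{eq} and real functions $\theta_1(t),\theta_2(t)$ such that
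\[
\sup_{0\le t\le T}\Bigl\|\lambda^{-1/2}u_a\Bigl(t,X+\frac y\lambda\Bigr)-e^{i\theta_1}\phi(y-y_0)-e^{i\theta_2}e^{iy}\Psi_a(y)\Bigr\|_{H^1_y}\to0\quad\text{as }a\downarrow0 .
\]
\end{theorem}

\subsection{The mechanism and the method}
Radiation moving to the right has $P<0$, whereas our solitons move to the right with $P>0$. In this sense they have negative inertia. We place a wide, low cloud of radiation in front of a soliton, moving with the same velocity. If $b=0$, the soliton is transparent. If $b\neq0$, it reflects slow waves almost totally, so the cloud presses on it, and the soliton responds by accelerating \emph{into} the cloud. When the mass of the cloud is $P(\phi)$, the pair has $E=P=0$ to leading order, and both parts accelerate at the same rate. The total mass is $M(\phi_{1,2s})+P(\phi_{1,2s})/s$, which tends to $M^*$ as $s\uparrow\bar s$. This gives a dynamical meaning to the momentum term in the definition of $M^*$.

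Joint acceleration of objects with opposite effective masses is known in optics as a \emph{diametric drive} \cite{BaP13,W13,SM19}; there the two objects have opposite dispersion. Growth of Sobolev norms by an arbitrary finite factor was obtained for other equations, by other mechanisms, in \cite{CKSTT10,GLPR18}.

The soliton and the cloud oscillate with different frequencies, so we look for a profile which is periodic in self-similar time. We construct it as a solution of an infinite system of ordinary differential equations in space, allowing small oscillating tails, in the spirit of Groves and Schneider \cite{GS01}. We then truncate the tails and correct the truncation so that the error is $O(e^{-c/a})$. Perturbations grow at most like $e^{o(1/a)}$ on $[0,T]$, so a true solution stays close.

\subsection{Organization of the paper}
Section \ref{sec:lin} establishes the reflection property; this is the only place where $b\ne0$ is used. The cloud is constructed in Section \ref{sec:cloud} and the periodic profile in Section \ref{sec:profile}. In Section \ref{sec:ext} we extend the profile to the whole line. The main results are proved in Section \ref{sec:proof}.

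\section{The linearized equation}\label{sec:lin}

\subsection{A transformed equation}
We first conjugate the linearized equation to one whose potential is proportional to $b$. For power nonlinearities, transformations of this kind were used in \cite{CGNT07,M22}.

\begin{lemma}\label{lem:darboux}
Let $\kappa$ and $\rho$ be as in \eqref{sol}, $L=S_{\omega,c}''(\phi_{\omega,c})$, and $\Theta=\frac12\int_0^x\rho$. There is a real-linear second order differential operator $\mathcal B$ with bounded coefficients such that $(iL)^2=0$ on $\ker\mathcal B$, and such that for every smooth solution of $i\del_t\eta=L\eta$ the function $z=\mathcal B\eta$ solves
\begin{equation}\label{z}
i\del_tz=-z''+\kappa^2z-\tfrac b3\rho^2\bigl(z-2e^{i\Theta}\bar z\bigr).
\end{equation}
\end{lemma}

\begin{proof}
For a nonvanishing solution $u=\sqrt\rho\,e^{i\vartheta}$ of \eqref{eq}, put
\[
\mathsf v=2\vartheta_x+\rho/2,\qquad D=\del_t+\mathsf v\del_x,\qquad\mathsf d=\rho^{-1}\del_x .
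\]
The equation becomes
\[
\rho_t+(\rho\mathsf v)_x=0,\qquad
D\mathsf v=\Bigl(2\frac{(\sqrt\rho)_{xx}}{\sqrt\rho}-\rho\mathsf v+\frac{3\gamma}8\rho^2\Bigr)_x .
\]
The first identity says that $D$ commutes with $\mathsf d$. With $F=\mathsf d^2\rho+\frac\gamma4\rho-\frac12\mathsf v$ and $G=\mathsf d\mathsf v$, the system reads
\[
D\rho=-\rho^2G,\qquad D\mathsf v=\mathsf d(\rho^2F)-\tfrac12\rho^2G .
\]
Hence $H=F+iG$ satisfies
\begin{equation}\label{H}
DH=i\mathsf d^2(\rho^2H)-\tfrac12\mathsf d(\rho^2H)+\tfrac{1-\gamma}4\rho^2\im H .
\end{equation}

On a soliton we have $\mathsf v=c$ and $(\rho'/\rho)^2=4\kappa^2+c\rho-\frac\gamma4\rho^2$, so $H=0$. Since \eqref{H} is a local differential consequence of \eqref{eq}, the variation $\dot H$ of $H$ along any solution $\eta$ of the linearized equation solves \eqref{H} with the coefficients of the soliton. In the moving frame, $z_0=\rho^{3/2}\dot H$ therefore solves
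\[
\del_tz_0=i\bigl(z_0''-\kappa^2z_0-\tfrac\gamma{16}\rho^2z_0\bigr)-\tfrac12\rho z_0'-\tfrac14\rho'z_0+\tfrac{1-\gamma}4\rho^2\im z_0 .
\]
As $(1-\gamma)/16=-b/3$, the function $\mathcal B\eta:=e^{i\Theta/2}z_0$ solves \eqref{z}.

We have $\rho H=(\log\rho)_{xx}+i\mathsf v_x+\frac\gamma4\rho^2-\frac12\rho\mathsf v$. Writing $\phi=\phi_{\omega,c}$, we see that $z_0$ is $2|\phi|(\eta/\phi)''$ plus $|\phi|$ times a first order expression in $\eta/\phi$ with bounded coefficients. The quotients $\phi^{(k)}/\phi$ are bounded, so $\mathcal B$ has bounded coefficients, and its kernel has real dimension four. Since $H$ vanishes on all solitons, this kernel contains $i\phi$, $\phi'$, $\del_\omega\phi$ and $\del_c\phi$. Their images under $L$ are $0$, $0$, $-\phi$ and $-i\phi'$. So they are independent, they span $\ker\mathcal B$, and $(iL)^2$ annihilates them.
\end{proof}

\subsection{Absence of resonances}
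From now on $s\in(0,\bar s)$, and
\[
\omega=s^{-2},\quad\kappa=\sqrt{\omega-1},\quad\delta=\kappa/10,\quad\phi=\phi_{\omega,2},\quad Q=e^{-iy}\phi,\quad A=P(\phi)>0 .
\]
Then
\[
Q''-\kappa^2Q+\cN_0(Q)=0,\qquad\cN_0(v):=i|v|^2v'-|v|^2v+b|v|^4v .
\]
Let $L_Q=e^{-iy}Le^{iy}=-\del_y^2+\kappa^2-\cN_0'(Q)$. A \emph{mode of order} $n\ge1$ is a pair $(\alpha,\beta)$ such that $\alpha e^{-in\kappa^2t}+\bar\beta e^{in\kappa^2t}$ solves $i\del_t\eta=L_Q\eta$. This is a complex-linear system which, up to coefficients of size $e^{-2\kappa|y|}$, reads
\[
\alpha''+(n-1)\kappa^2\alpha=0,\qquad\beta''-(n+1)\kappa^2\beta=0 .
\]
It is formally self-adjoint, and the flux
\begin{equation}\label{flux}
\im(\bar\alpha\alpha'+\bar\beta\beta')+\tfrac12|Q|^2(|\alpha|^2-|\beta|^2)
\end{equation}
is independent of $y$.

\begin{proposition}\label{prop:modes}
Let $b\ne0$. For all but countably many $s$ the following properties hold\textup:
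\begin{enumerate}[\rm(i)]
\item No nonzero mode of any order is $O(e^{-\delta y})$ on the whole line.
\item No nonzero mode of order one is bounded.
\item $\kappa^{-2}$ is not an integer.
\end{enumerate}
\end{proposition}

\begin{proof}
Only (i) and (ii) need a proof. The derivatives of a mode obey the same bounds as the mode. By Lemma \ref{lem:darboux}, a time-periodic solution annihilated by $\mathcal B$ satisfies $\del_t^2\eta=0$, so $\mathcal B$ is injective on modes. It thus suffices to prove (i) and (ii) for \eqref{z}. We rescale so that $\kappa=1$; the velocity becomes $c=2s/\sqrt{1-s^2}$. The modes of \eqref{z} solve
\[
\alpha''+(n-1)\alpha=-\tfrac b3\rho^2(\alpha-2e^{i\Theta}\beta),\qquad
\beta''-(n+1)\beta=-\tfrac b3\rho^2(\beta-2e^{-i\Theta}\alpha).
\]
We consider this system for all $c\in\R$.

The operators on the left are invertible on $e^{-\delta y}L^\infty(\R)$. Indeed, the inverse of $\del_y^2+\nu$ has the kernel
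\begin{equation}\label{kernel}
\frac{\sin\sqrt\nu(y'-y)}{\sqrt\nu}\mathbf 1_{y'>y}\quad(\nu\ge0),\qquad
-\frac{e^{-\sqrt{|\nu|}\,|y-y'|}}{2\sqrt{|\nu|}}\quad(\nu<-\delta^2).
\end{equation}
After this inversion the right-hand side defines a compact operator. By \eqref{sol} it is analytic in $c$ near $\R$, and its norm is $O(c^{-2})$ as $c\to-\infty$. The analytic Fredholm theorem gives (i) outside a discrete set of $c$ for each $n$.

Let $n=1$ and let $c$ be outside this set. There is a unique solution $(\alpha_c,\beta_c)\in(1,0)+e^{-\delta y}L^\infty$, and every bounded solution is a multiple of it. If it is bounded, then
\[
0=\int\alpha_c''=-\frac b3\int\rho^2(\alpha_c-2e^{i\Theta}\beta_c).
\]
The last expression is meromorphic in $c$. As $c\to-\infty$ it equals $-\frac b3\int\rho^2+O(c^{-4})$, where $\int\rho^2\asymp c^{-2}$. Hence it has only countably many zeros.
\end{proof}

We fix such an $s$. The modes of order one which are bounded at $-\infty$ form a two-dimensional space, so one of them does not grow exponentially at $+\infty$. By (ii) it is unbounded. We normalize it so that, together with first derivatives,
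\begin{equation}\label{star}
\alpha_*=\begin{cases}y+\ell_++O(e^{-\kappa y}),&y>0,\\ \ell_-+O(e^{-\kappa|y|}),&y<0,\end{cases}
\qquad\beta_*=O(e^{-\kappa|y|}).
\end{equation}
Comparing \eqref{flux} at $\pm\infty$ shows that $\ell_+$ is real. We replace $Q$ by a translate for which $\ell_+=1$. For slow waves on its right, the soliton then acts as a Dirichlet wall at $y=-1$.

\section{The cloud of radiation}\label{sec:cloud}

\subsection{Self-similar variables}
With \eqref{param}, we set
\begin{equation}\label{ss}
u=\lambda^{1/2}e^{i(\tau+y-ay^2/4)}v(\tau,y),\qquad\tau=a^{-1}\log\lambda,\qquad y=\lambda(x-X),
\end{equation}
and $q:=1-ay/2=x/X$. Then \eqref{eq} becomes
\begin{equation}\label{v}
i\del_\tau v+v''+(q^2-1)v+\cN(v)=0,\qquad\cN(v):=i|v|^2v'-q|v|^2v+b|v|^4v .
\end{equation}
Let $\eps>0$ be a small constant depending only on $b$ and $s$. We write
\[
h=\sqrt a,\qquad y_-=-6\eps/a,\qquad y_1=\eps/a,\qquad y_+=(2+6\eps)/a,
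\]
so that $q(y_-)=1+3\eps$ and $q(y_+)=-3\eps$.

From here on $a$ is small, and $c,C$ denote positive constants independent of $a$. A quantity is called \emph{negligible} if it is $O(e^{-c/a})$. We fix a smooth $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$.

\subsection{The ground state}
Let $\mu\asymp h$ and $V_0=\mu+q^2-1$. Let $\tilde q\ge1/4$ be a smooth function of $q$ which equals $q$ for $q\ge1/2$. Put $g(y,\rho)=\tilde q\rho-\frac{3\gamma}{16}\rho^2$, and consider
\begin{equation}\label{Phi}
\Phi''+V_0\Phi=g(y,\Phi^2)\Phi\ \text{ on }[-1,y_+],\qquad\Phi(-1)=\Phi(y_+)=0 .
\end{equation}
For a real solution, $\Psi:=\Phi\exp(-\frac i4\int_{-1}^y\Phi^2)$ satisfies
\begin{equation}\label{Psi}
\Psi''+V_0\Psi+\cN(\Psi)=(\tilde q-q)\Phi^2\Psi .
\end{equation}

\begin{lemma}\label{lem:cloud}
The problem \eqref{Phi} has a unique positive solution with $\Phi^2\le2\mu$, and it depends continuously on $\mu$. With $p=\Phi'(-1)$, the following properties hold\textup:
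\begin{enumerate}[\rm(i)]
\item $\|\Phi\|_{L^2}^2\asymp\mu^2/a$ with absolute constants, $\|\Phi'\|_{L^2}^2\le Ch$, and
$p^2=a(\|\Phi\|_{L^2}^2+O(h))$.
\item $|\Psi|+|\Psi'|\le C\min(h\br y,h^{1/2}e^{-hy})$, and this quantity is negligible for $y\ge y_1$. Moreover $\Psi-p(y+1)$ and its derivative are $O(a\br y^4)$.
\item The operator $L_\Psi=-\del_y^2-V_0-\cN'(\Psi)$ on $[0,y_+]$ with Dirichlet conditions is invertible, and $\|L_\Psi^{-1}f\|_{W^{1,\infty}}\le Ca^{-7/8}\|f\|_{L^2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The constant $\sqrt{2\mu}$ is a supersolution. Any positive arch of the function $\frac14\sqrt\mu\sin(\frac12\sqrt\mu(y-y'))$ contained in $[-1,\mu/2a]$ is a subsolution, because $V_0\ge\mu/2$ there. Since $\del_\rho g\ge1/8$ for $\rho\le2\mu$, there is exactly one positive solution below $\sqrt{2\mu}$; see \cite{BO86}. It lies above all these arches, so
\begin{equation}\label{lower}
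\Phi\ge c\min(\mu(y+1),\sqrt\mu)\quad\text{on }[-1,\mu/4a].
\end{equation}
Continuity in $\mu$ follows from uniqueness and compactness.

The function $\Phi$ first increases and then decreases. Otherwise a local minimum, where $V_0-g\le0$, would be followed by a higher local maximum, where $V_0-g\ge0$. This is impossible, since $V_0-g$ is strictly decreasing in $y$ and $\rho$ on $\{V_0>0\}$, and negative elsewhere. For $y\ge3\mu/a$ we have $\Phi''\ge\mu\Phi$. Together with \eqref{lower}, these facts give
\begin{equation}\label{decay}
\Phi(y')\le Ce^{-h(y'-y)}\Phi(y)\qquad\text{for }h^{-1/2}\le y\le y' .
\end{equation}

(i), (ii) The size of $\|\Phi\|_{L^2}$ follows from \eqref{lower}, from $\Phi^2\le2\mu$, and from the decay beyond $3\mu/a$. Multiplying \eqref{Phi} by $\Phi$ bounds $\|\Phi'\|_{L^2}$. The exponential bound in (ii) follows from \eqref{decay} and $|\Phi''|\le C\Phi$. Since $\Phi''\ge c\Phi$ for $y\ge y_1/2$, the solution is negligible for $y\ge y_1$. Next,
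\[
\bigl(\Phi'^2+V_0\Phi^2-\tfrac12\tilde q\Phi^4+\tfrac\gamma{16}\Phi^6\bigr)'=-aq\Phi^2-\tfrac12\tilde q'\Phi^4 .
\]
Integration gives the formula for $p^2$ and the bound $|\Phi'|\le Ch$. Then $|\Phi''|\le Ca\br y^2$ by \eqref{Phi}, which completes (ii).

(iii) Up to a negligible error we may replace $q$ by $\tilde q$ in $\cN'(\Psi)$. For $w=(\Psi/\Phi)(w_1+iw_2)$ with $w_1,w_2$ real, integration by parts gives, as in \cite[Lemma 2.3]{FH22},
\[
\br{L_\Psi w,w}=\int\Phi^2\Bigl|\Bigl(\frac{w_1}\Phi\Bigr)'\Bigr|^2+2\,\del_\rho g\,\Phi^2w_1^2+\Bigl(\Phi\Bigl(\frac{w_2}\Phi\Bigr)'+\frac12\Phi^2w_1\Bigr)^2 .
\]
This is at least $\frac12\sum_k\int\Phi^2|(w_k/\Phi)'|^2$. The weighted Hardy inequality \cite{Mu72} states that $\int\Phi^2f^2\le4B\int\Phi^2f'^2$ if $f(0)=0$, where
\[
B=\sup_y\int_0^y\Phi^{-2}\int_y^{y_+}\Phi^2 .
\]
For $y\le h^{-1/2}$ the two factors are $O(a^{-1})$ and $O(1)$, by \eqref{lower}. For larger $y$ they are $O(a^{-1}+h^{-1}\Phi(y)^{-2})$ and $O(h^{-1}\Phi(y)^2)$, by \eqref{decay}. So $B\le C/a$, and $L_\Psi\ge ca$.

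For $w=L_\Psi^{-1}f$ we obtain $\|w\|_{L^2}\le Ca^{-1}\|f\|_{L^2}$ and
\[
\|w'\|_{L^2}^2\le C\|f\|_{L^2}\|w\|_{L^2}+Ch\|w\|_{L^2}^2\le Ca^{-3/2}\|f\|_{L^2}^2 .
\]
Hence $\|w\|_{L^\infty}\le Ca^{-7/8}\|f\|_{L^2}$. The equation on unit intervals gives the same bound for $w'$.
\end{proof}

By (i) we can fix an interval $J=[c_1h,c_2h]$ such that $\|\Phi\|_{L^2}^2<A/2$ for $\mu=c_1h$, and $\|\Phi\|_{L^2}^2>2A$ for $\mu=c_2h$. We always take $\mu\in J$.

\section{A periodic profile}\label{sec:profile}

In this section we join the soliton to the cloud. We seek a solution of \eqref{v} of the form $e^{-i\mu\tau}v((\kappa^2+\mu)\tau,y)$, where $v(\theta,y)=\sum_{j\in\mathbb Z}v_j(y)e_j$ and $e_j=e^{-ij\theta}$. The equation is
\begin{equation}\label{per}
v''+Vv+\cN(v)=0,\qquad(Vv)_j=V_jv_j,
\end{equation}
with
\[
V_j=\nu_j+q^2-1,\qquad\nu_j=\mu+j(\kappa^2+\mu).
\]
The cloud occupies the harmonic $j=0$, and the soliton the harmonic $j=-1$. We use the pointwise norms
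\[
|v|_0=\sum_j\br j^{10}|v_j(y)|,\qquad|v|_1=\sum_j\br j^{10}\bigl(\br j^{1/2}|v_j(y)|+|v_j'(y)|\bigr),
\]
and the inequality $|vw|_0\le C|v|_0|w|_0$. Subscripts such as $v_{<0}$ or $v_{\ne0}$ select harmonics.

\begin{proposition}\label{prop:profile}
For small $a$ there exist $\mu\in J$, with $\|\Phi\|_{L^2}^2\to A$ as $a\downarrow0$, and a function $v$ defined for $y\in I=[y_-+1,y_+]$, with the following properties\textup:
\begin{enumerate}[\rm(i)]
\item The left-hand side of \eqref{per} and its first six $y$-derivatives are negligible. For $l\le1$ and $k\le8$ we have $|\del_\theta^l\del_y^kv|\le C|v|_1+O(e^{-c/a})$.
\item $|v-Qe_{-1}-\chi\Psi|_1\to0$ in $L^2(I)\cap L^\infty(I)$.
\item For $q\le0$ we have $|v|_1\le Ca^{5/6}$. For $q\ge1+\eps/4$ we have $|v|_1\le Ca^{5/8}$ and $|v_{\neq0}|_1\le Ca^{7/8}$.
\end{enumerate}
\end{proposition}

\subsection{Linear estimates on the right of the soliton}
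Write $\cN'(\Psi)w=\mathsf Pw+\mathsf P^\sharp\bar w$. Here $\mathsf P^\sharp$ is a function of size $(|\Psi|+|\Psi'|)^2$, and $\mathsf P$ is the sum of $i\Phi^2\del_y+i\Phi\Phi'$ and a real potential of size $\Phi^2$. Let $\varpi=1$ on $[0,y_1]$ and $\varpi=a^{-1/6}$ on $(y_1,y_+]$. Put
\[
\tilde V_j=\nu_j+(q^2-1)\mathbf 1_{[y_-,y_1]}.
\]

\begin{lemma}\label{lem:right}
For $j\ge1$ the operator $\del_y^2+V_j+\mathsf P$ on $[0,y_+]$ has a null solution $\psi_j$ and a right inverse $G_j$, continuous in $\mu$, such that $\psi_j(y_+)=G_jf(y_+)=0$ and, uniformly in $j$,
\[
\sqrt j|\psi_j|+|\psi_j'|\le C\varpi,\qquad\sqrt j|G_jf|+|(G_jf)'|\le C\varpi\int_0^{y_+}\varpi|f| .
\]
Moreover there is a real solution $\psi_j^0$ of $\psi''+\tilde V_j\psi=0$, with $j\psi_j^0(0)^2+\psi_j^{0\,\prime}(0)^2=1$, such that
\[
\sqrt j|\psi_j-\psi_j^0|+|(\psi_j-\psi_j^0)'|\le Ca\br y^3\quad\text{on }[0,y_1].
\]
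\end{lemma}

\begin{proof}
Factoring out $\exp(-\frac i2\int_0^y\Phi^2)$ reduces the equation to a real one,
\[
w''+(V_j+O(\Phi^2))w=0 .
\]
On an interval where $V_j\asymp j$, the quantity $V_jw^2+w'^2$ changes by a bounded factor, because $\int(|V_j'|+\Phi^2)\le C$. If $j\kappa^2>1$, this applies on all of $[0,y_+]$.

By Proposition \ref{prop:modes} (iii), the finitely many remaining $j$ satisfy $j\kappa^2<1$. For small $\eps$, the function $V_j$ is then bounded below on $[0,2y_1]$ by a positive constant, and it has one simple zero in the variable $q$. Put $k=(|V_j|+a^{2/3})^{1/2}$ and $d=\int_0^y\max(-V_j,0)^{1/2}$. On $[y_1,y_+]$, where $\Phi$ is negligible, the Airy approximation at a simple turning point \cite[Chapter 11]{Ol74} gives real solutions $w_\pm$ with Wronskian one and
\[
|w_\pm|+|w_\pm'|\le Ck^{-1/2}e^{\pm d},\qquad w_-(y_+)=0 .
\]
These bounds extend to $[0,y_1]$ by the previous paragraph, and $k^{-1/2}\le C\varpi$. The Wronskian shows that the Cauchy data of $w_-$ at $0$ have size $\asymp1$.

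In both cases, let $\psi_j$ correspond to the solution which vanishes at $y_+$ with negative slope and for which $(\sqrt jw(0),w'(0))$ is a unit vector. Let $G_j$ be the Green operator formed with it and with the solution whose data at $0$ are orthogonal to this vector. The bounds follow since $d$ is nondecreasing. Finally, take $\psi_j^0$ with the same unit vector as data, and use $\int_0^y\Phi^2\le Ca\br y^3$.
\end{proof}

For $j\le-1$ and small $\eps$ we have $V_j,\tilde V_j\le-\kappa^2|j|/2$. The Dirichlet Green function $G_j(y,y')$ of $\del_y^2+V_j$ on $[0,y_+]$ then satisfies
\begin{equation}\label{evan}
|j|^{1/2}|G_j|+|\del_yG_j|\le Ce^{-c|y-y'|}.
\end{equation}
The same is true for $\del_y^2+\tilde V_j$ on $(-\infty,0]$.

\subsection{Linear estimates near the soliton}
We switch off the nonlinearity at $y_-$. With $\chi_-=\chi(\cdot-y_-)$, put
\[
\cN_-(v)=\chi_-\cN(v)+\tfrac i4\chi_-'|v|^2v .
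\]
This is the gradient of the functional
\begin{equation}\label{grad}
\int\chi_-\Bigl(\tfrac14\re(i|v|^2v'\bar v)-\tfrac q4|v|^4+\tfrac b6|v|^6\Bigr)dy .
\end{equation}
Let $\cK=\cN_-'(Qe_{-1})$ and $\cA=\del_y^2+\tilde V+\cK$ on $\R$. The operator $\cA$ acts separately on the blocks $(w_j,\overline{w_{-2-j}})$, $j\ge0$, and on $w_{-1}$. Set
\[
\|w\|_{X}=\sup_\R e^{\delta y}|w|_1,\qquad\|F\|_Y=\sup_\R e^{\delta y}|F|_0,\qquad\mathcal Z=\operatorname{span}_\R\{iQ,Q'\}.
\]

\begin{lemma}\label{lem:inner}
Let $\eps$ be small. For each $F\in Y$ there is a unique pair $(w,\sigma)\in X\times\mathcal Z$ with $w_{-1}\perp\mathcal Z$ and $\cA w+F=\sigma e_{-1}$. It satisfies $\|w\|_X+\|\sigma\|_{L^2}\le C\|F\|_Y$.
\end{lemma}

\begin{proof}
The kernels \eqref{kernel} show that the inverse of $(\del_y^2+\nu_j)_j$ is bounded from $Y$ to $X$. On the blocks with $j\ge j_0$, we remove the first order part of $\cK$ by factoring out $\exp(-\frac i2\int\chi_-|Q|^2)$. What remains of $\cA-\del_y^2-\nu$ is of order zero, and has norm $O(j_0^{-1/2})$ from $X$ to $Y$. For large $j_0$ a Neumann series applies.

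Each of the finitely many other blocks is within $O(\eps+h)$ of the corresponding block of
\[
\cA_0=\del_y^2+j\kappa^2+\cN_0'(Qe_{-1}),
\]
which is a compact perturbation of an invertible operator. For $j\ge0$ its kernel consists of modes of order $j+1$, and it is trivial by Proposition \ref{prop:modes} (i). For $j=-1$ the block is $-L_Q$, whose kernel is $\mathcal Z$ \cite[Proposition 1.2]{FH22} and whose range is $\mathcal Z^\perp$. The claim follows by perturbation.
\end{proof}

We now fix $\eps$, and introduce two kinds of special solutions. Put $\mathcal T=[\del_y^2,\chi]+\cK\chi$. By \eqref{star}, the function
\[
\Gamma=(\alpha_*-(y+1)\chi)e_0+\overline{\beta_*}\,e_{-2}
\]
belongs to $X$, and
\begin{equation}\label{Gamma}
\cA\Gamma+\mathcal T(y+1)=\ell_-\tilde V_0\mathbf 1_{y<0}\,e_0+O(he^{-\delta|y|}).
\end{equation}

For a sequence $\zeta=(\zeta_j)_{j\ge1}$ let $\|\zeta\|=\sum\br j^{10}|\zeta_j|$. Let $w^\zeta$ be given by Lemma \ref{lem:inner} with $F=\mathcal T\sum\zeta_j\psi_j^0e_j$. For $j\ge1$ its $j$-th harmonic has the form $\zeta_j\gamma_j$. We put
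\[
\xi_j=(\sqrt j\gamma_j(y_-),\gamma_j'(y_-))\in\mathbb C^2 .
\]
The energy argument of Lemma \ref{lem:right} for $j\ge1$, and \eqref{evan} for $j\le-1$, show that every $w\in X$ satisfies
\begin{equation}\label{left}
\sup_{y\le0}|w_{\ne0}|_1\le C|w_{\neq0}|_1(0)+C\int_{-\infty}^0|(w''+\tilde Vw)_{\ne0}|_0\,dy .
\end{equation}
In particular $|w^\zeta|_1\le C\|\zeta\|$ on $\R$, and $|\xi_j|\le C$.

The construction of $\xi_j$ makes sense for any complex solution $\psi$ in place of $\psi_j^0$. It defines a uniformly bounded matrix $(\sqrt j\psi(0),\psi'(0))\mapsto\xi_j$. The function $\chi\psi e_j+w^\zeta$ is annihilated by $\cA$, which conserves \eqref{flux} with $\chi_-|Q|^2$ in place of $|Q|^2$. Hence this matrix preserves the form $\im(\bar z_1z_2)$ on $\mathbb C^2$, and its determinant has modulus one. As $\psi_j^0$ is real, we conclude that
\begin{equation}\label{xi}
|\xi_j|\asymp1,\ \text{ and $\xi_j$ is a complex multiple of a real vector.}
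\end{equation}

\subsection{Construction of the profile}

\begin{proof}[Proof of Proposition \ref{prop:profile}]
The unknowns are $\mu\in J$, a sequence $\zeta$, a function $r$ on $[0,y_+]$, and a function $w$ on $[y_-,y_1]$. We set
\begin{equation}\label{ansatz}
v^R=\Psi+\sum_{j\ge1}\zeta_j\psi_je_j+r,\qquad v=\chi v^R+\chi(y_1-y)\,(Qe_{-1}+w).
\end{equation}
Let $\Upsilon(y)=h(1+h|y|)^{-1/4}$. On $[y_-,0]$ we have $\Upsilon\ge ca^{5/8}$ and $\int\Upsilon^2\le Ch^{1/2}$. Let $\mathcal C$ be the convex set defined by
\begin{align*}
&\|\zeta\|\le B_2a,\qquad|r|_1\le a^{17/16}\varpi,\qquad|r_{<0}|_1\le a^{5/4},\\
&|w|_1\le B_1he^{-\delta y}\quad\text{for }y\ge0,\\
&|w_0|+|w_0'|\le B_1\Upsilon,\quad|w_{\ne0}|_1\le B_1he^{-\delta|y|}+a^{7/8}\quad\text{for }y\le0 .
\end{align*}
We choose first $B_1$, then $B_2$, and finally $a$. In Steps 1--3, $C$ is independent of $B_1$ and $B_2$, the constant $C_1$ may depend on $B_1$, and $C_2$ may depend on both. We shall define a map $(\mu,\zeta,r,w)\mapsto(\mu^*,\zeta^*,r^*,w^*)$ of $\mathcal C$ into itself.

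\smallskip\noindent\textbf{Step 1.} \emph{The right side.}
Put $\varrho=v^R-\Psi$, so that $|\varrho|_1\le C_2a\varpi$. Write $\cN(v^R)=\cN(\Psi)+\cN'(\Psi)\varrho+\mathcal Q$. By Lemma \ref{lem:cloud} (ii),
\[
|\mathcal Q|_0\le C_2(a^2h^{1/2}e^{-hy}+a^3\varpi^3).
\]
Hence $\int\varpi|\mathcal Q|_0\le C_2a^{4/3}$ and $\|\mathcal Q_0\|_{L^2}\le C_2a^2$. Define
\[
r_j^*=\begin{cases}-G_j(\mathsf P^\sharp\overline{r_{-j}}+\mathcal Q_j),&j\ge1,\\
L_\Psi^{-1}\mathcal Q_0,&j=0,\\
-G_j(\cN'(\Psi)\varrho+\mathcal Q)_j,&j\le-1 .\end{cases}
\]
Since $\int\varpi|\mathsf P^\sharp|\le C$, Lemma \ref{lem:right}, Lemma \ref{lem:cloud} (iii) and \eqref{evan} give
\[
|r^*_{>0}|_1\le C_2a^{5/4}\varpi,\qquad|r_0^*|_1\le C_2a^{9/8},\qquad|r^*_{<0}|_1\le C_2a^{3/2}.
\]
So $r^*$ obeys the required bounds. If $r^*=r$, then $v^R(y_+)=0$, and $v^R$ solves \eqref{per} up to the right-hand side of \eqref{Psi}. That term is negligible and vanishes on $[0,y_1]$. We also note that on $[0,y_1]$
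\begin{equation}\label{vR}
\Bigl|v^R-p(y+1)-\sum\zeta_j\psi_j^0e_j\Bigr|_1\le Ca\br y^4 .
\end{equation}

\smallskip\noindent\textbf{Step 2.} \emph{The soliton.}
Put $Z=\chi v^R+w$. If $r^*=r$, then the equation
\begin{equation}\label{sigma}
(\del_y^2+\tilde V)(Qe_{-1}+Z)+\cN_-(Qe_{-1}+Z)=\sigma e_{-1}\quad\text{on }(-\infty,y_1]
\end{equation}
is implied by $\cA w+F=\sigma e_{-1}$, where $F=\mathbf 1_{y\le y_1}(\mathcal Tv^R+F')$ and
\begin{align*}
F'={}&(Q''+\tilde V_{-1}Q+\cN_-(Q))e_{-1}\\
&+\cN_-(Qe_{-1}+Z)-\cN_-(Qe_{-1})-\cK Z-\chi\cN(v^R).
\end{align*}
Only the values of $w$ on $[y_-,y_1]$ enter $F$.

The first line of $F'$ is $O(a\br ye^{-\kappa|y|})$. In the second line, the terms containing $Q$ are at least quadratic in $Z$, and $|Z|_1\le C_1\min(h\br y,h^{1/2})$. The remaining part is $\cN_-(Z)-\chi\cN(v^R)$. It is $O(C_1h^3)$ on $[0,1]$ and $O(h|w|_1)$ for $y\ge1$. Therefore
\begin{equation}\label{F}
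|F'-\mathbf 1_{y<0}\,\cN_-(w)|_0\le C_1ae^{-\delta|y|}\quad\text{for }y\le y_1 .
\end{equation}
Let $(w^*,\sigma)$ be given by Lemma \ref{lem:inner} for this $F$. From \eqref{Gamma}, \eqref{vR} and \eqref{F} we obtain
\begin{equation}\label{wstar}
w^*=p\Gamma+w^\zeta+\tilde w,\qquad\|\tilde w\|_X+\|\sigma\|_{L^2}\le C_1a .
\end{equation}
In particular $|w^*|_1\le Che^{-\delta y}$ for $y\ge0$.

\smallskip\noindent\textbf{Step 3.} \emph{The left side.}
For $y<0$, the relations \eqref{Gamma}, \eqref{F} and \eqref{wstar} give
\[
|\tilde w''+\tilde V\tilde w+p\ell_-\tilde V_0e_0+\cN_-(w)|_0\le C_1ae^{-\delta|y|}.
\]
We have $|\cN_-(w)_{\ne0}|_0\le C_1\Upsilon^2|w_{\ne0}|_1$, whose integral is at most $C_1a^{9/8}$. So \eqref{left} yields
\begin{equation}\label{tw}
|\tilde w_{\ne0}|_1\le C_1a\quad\text{for }y\le0 .
\end{equation}

On $[y_-,0]$ the function $z=\tilde w_0+p\ell_-$ satisfies
\[
|z''+V_0z|\le C_1(ae^{-\delta|y|}+\Upsilon^3),\qquad|z(0)|\le Ch,\qquad|z'(0)|\le C_1a .
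\]
Let $k=V_0^{1/2}\asymp(h+a|y|)^{1/2}$, so that $\Upsilon\asymp h^{5/4}k^{-1/2}$. Both $|k'|/k^2$ and $\int k^{-1/2}|(k^{-1/2})''|$ are $O(h^{1/2})$. Variation of constants with the functions $k^{-1/2}e^{\pm i\int k}$ therefore gives
\[
k^{1/2}|z|+k^{-1/2}|z'|\le Ch^{5/4}+C_1h^{7/4}|\log h| .
\]
Thus $|z|+|z'|\le C\Upsilon$. For large $B_1$, the function $w^*$ obeys all the required bounds.

Finally let $d_j=(\sqrt j\tilde w_j(y_-),\tilde w_j'(y_-))$, let $\Pi$ be the nearest point projection onto $J$, and define
\[
\zeta_j^*=-\frac{\br{d_j,\xi_j}_{\mathbb C^2}}{|\xi_j|^2},\qquad\mu^*=\Pi\bigl(\mu-(\sigma,Q')\bigr).
\]
By \eqref{xi} and \eqref{tw} we have $\|\zeta^*\|\le C_1a$, and we take $B_2=C_1$.

Give $\mathcal C$ the topology of convergence of $\mu$, of each $\zeta_j$, and of each harmonic in $C^1$. The weights $\br j^{10}$ make products continuous, and all our linear operators act blockwise, so the map is continuous. Each harmonic of the image is bounded in $W^{2,\infty}$, so the image is relatively compact. The Schauder--Tychonoff theorem provides a fixed point. It remains to show that $\sigma$ is negligible there.

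\smallskip\noindent\textbf{Step 4.} \emph{Balance of momentum.}
Let $[\,\cdot\,]$ denote the mean in $\theta$, and put
\[
\mathcal P(y)=\sum_j(|v_j'|^2+V_j|v_j|^2)+\bigl[-\tfrac q2|v|^4+\tfrac b3|v|^6\bigr].
\]
Let $R=\kappa^{-1}|\log a|$. On $[-R,R]$, the equation \eqref{sigma} gives
\[
\mathcal P'=-aq[|v|^2]+\tfrac a4[|v|^4]+2\re(\sigma\overline{v_{-1}'}).
\]
By \eqref{star}, \eqref{vR} and \eqref{wstar}, we have in the norm $|\cdot|_1$
\[
v=p(y+1)+O(aR^4)\ \text{ at }y=R,\qquad v=p\ell_-+O(a^{9/10})\ \text{ at }y=-R,
\]
and $v=Qe_{-1}+O(hR)$ in between. Hence $\mathcal P(R)=p^2+o(a)$ and $\mathcal P(-R)=o(a)$. By \eqref{mom}, $A=-\|Q\|_{L^2}^2+\frac14\|Q\|_{L^4}^4$. Integrating $\mathcal P'$ and using Lemma \ref{lem:cloud} (i), we find
\[
2(\sigma,Q')=p^2-aA+o(a)=a\bigl(\|\Phi\|_{L^2}^2-A+o(1)\bigr).
\]
This is negative at the left endpoint of $J$ and positive at the right one. Since $\mu=\mu^*$, the point $\mu$ is interior. It follows that $(\sigma,Q')=0$ and $\|\Phi\|_{L^2}^2\to A$.

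\smallskip\noindent\textbf{Step 5.} \emph{Balance of flux.}
The function $Qe_{-1}+w$ is negligible near $y_1$. So $v''+Vv+\cN_-(v)-\sigma e_{-1}$ is negligible on $[y_-,y_+]$. We pair this expression with $\del_\theta v$ and integrate in $\theta$ and $y$. The potential contributes nothing. Neither does $\cN_-$, since it gives the $\theta$-derivative of \eqref{grad}. As $v(y_+)=0$, we obtain
\[
|(\sigma,iv_{-1})|\le\Bigl|\sum_jj\im(\overline{v_j}v_j')(y_-)\Bigr|+O(e^{-c/a}).
\]
For $j\ge1$ the vector $(\sqrt jv_j,v_j')(y_-)=\zeta_j\xi_j+d_j$ is orthogonal to $\xi_j$. By \eqref{xi} it is a complex multiple of a real vector, so its term vanishes. For $j\le-1$, the equation \eqref{sigma} extends $v_j$ to $y<y_-$ as a decaying solution of $v_j''+\nu_jv_j=0$, with the negligible source $\sigma$ when $j=-1$. These terms vanish or are negligible.

Thus $(\sigma,iv_{-1})$ is negligible. Since $(\sigma,Q')=0$ and $v_{-1}-Q\to0$ uniformly, $\sigma\in\mathcal Z$ is negligible.

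\smallskip
We have shown that $v$ solves \eqref{per} on $I$ up to a negligible error. Differentiating the equations for $v^R$ and $Qe_{-1}+w$ costs half a power of $\br j$ for each $y$-derivative, and this gives (i). The properties (ii) and (iii) follow from the definition of $\mathcal C$.
\end{proof}

\section{Extension to the whole line}\label{sec:ext}

We fix $K>1$. Constants may now depend on $K$, and $0\le t\le T\le1/a$. In this section we turn the profile into an approximate solution of finite energy with negligible error.

\subsection{Truncation of the tails}
For $q\ge1+\eps$ let $k=V_0^{1/2}\ge c$ and $\beta(q)=\int_{1+\eps}^qk^{-1}dq$. Choose $z_\pm=c_\pm k^{-1/2}e^{\pm i\int k\,dy}$ so that $z_++z_-$ has the Cauchy data of $v_0$ at $q=1+\eps$. Then $|c_\pm|\le Ca^{5/8}$, and
\[
z_\pm''+V_0z_\pm=O(a^{21/8}),\qquad v_0''+V_0v_0=O(a^{15/8}).
\]
Hence $v-z_+-z_-=O(a^{7/8})$ for $1+\eps\le q\le1+2\eps$, together with its derivatives.

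Let $\chi_0\in C_c^\infty(-2\eps,1+2\eps)$ equal one on $[-\eps,1+\eps]$. Let $\Xi\in C_c^\infty(\R)$ be such that $\Xi(a\tau\pm\beta(q))=1$ for $0\le a\tau\le\log K$ and $1+\eps\le q\le1+2\eps$. Let $W(t,x)$ correspond through \eqref{ss} to the function
\[
e^{-i\mu\tau}\Bigl(\chi_0(q)\,v((\kappa^2+\mu)\tau,y)+\mathbf 1_{q>1}(1-\chi_0(q))\sum_\pm\Xi(a\tau\pm\beta(q))\,z_\pm\Bigr).
\]
Since $\beta(q)\to\infty$ as $q\to\infty$, it is supported in $|q|\le C$.

The factors $\Xi(a\tau\pm\beta)$ are annihilated by $\del_\tau\pm2k\del_y$, so they create errors of size $a^{21/8}$ only. The nonlinear terms in the tails and the cutoff on the left create errors of size $a^{15/8}$. The cutoff on the right creates an error of size $a^{11/6}$. Therefore
\begin{equation}\label{W}
\cR(W)=f_0+f_1+f_2,\qquad\|f_1\|_{L^1_tH^4}+\|f_2\|_{L^1_tH^4}\le Ca^{11/6-3/2}=Ca^{1/3}.
\end{equation}
Here $f_0$ is negligible in $H^4$, $f_1$ is supported in $q\ge1+\eps$, and $f_2$ is supported in $q\le-\eps$.

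\subsection{A solution operator with one-sided decay}
We must remove $f_1$ and $f_2$ without disturbing the soliton. This is possible because the curves $q=\text{const}$ bend toward it. The same convexity underlies the Carleman estimates of \cite{EKPV06}.

\begin{lemma}\label{lem:carleman}
Let $Y\in C^2[0,T]$ satisfy $\ddot Y\ge c_0a$. For small $\eps_1=\eps_1(c_0)>0$, define $\Lambda$ by $\Lambda(x)=0$ for $x\le0$ and $\Lambda'(x)=\min(\eps_1ax,1/2)$ for $x>0$. Put
\[
\|f(t)\|_{H^k_\Lambda}=\sum_{l\le k}\|e^{\Lambda(x-Y(t))}\del_x^lf(t)\|_{L^2}.
\]
There is a linear right inverse $\mathcal G$ of $i\del_t+\del_x^2$ on $[0,T]\times\R$ such that
\[
\|\mathcal Gf\|_*:=\|\mathcal Gf\|_{L^\infty_tH^3_\Lambda}+\|\mathcal Gf\|_{L^4_tW^{3,\infty}}\le C\|f\|_{L^1_tH^3_\Lambda}.
\]
\end{lemma}

\begin{proof}
Let $x_n=n/h$ and $\sigma_n=\Lambda'(x_n)$. Let $J_0=(-\infty,x_1]$ and $J_n=[x_{n-1},x_{n+1}]$ for $n\ge1$. Take a partition of unity $\chi_n$ subordinate to these intervals, with uniformly bounded derivatives. With $\mathsf e(z)=\pi^{-1/2}\int_{-\infty}^ze^{-w^2}dw$ and $D=-i\del_x$, define
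\begin{gather*}
E_n(t,t')=\Bigl(\mathbf 1_{t'<t}-\mathsf e\Bigl(\frac{2D-\dot Y(t')-2i\sigma_n}{\sqrt{2c_0a}}\Bigr)\Bigr)e^{i(t-t')\del_x^2},\\
\mathcal Gf(t)=-i\sum_n\int_0^TE_n(t,t')\,\chi_n(\cdot-Y(t'))f(t')\,dt' .
\end{gather*}
This differs from the Duhamel integral by a free solution.

We claim that for $0\le\sigma\le1$
\begin{equation}\label{En}
\|e^{\sigma(x-Y(t))}E_n(t,t')e^{-\sigma(x-Y(t'))}\|_{L^2\to L^2}\le e^{2(\sigma-\sigma_n)^2/(c_0a)}.
\end{equation}
The conjugation replaces the frequency $\xi$ by $\xi+i\sigma$. Put $\varsigma=2\xi-\dot Y(t')$. The propagator and the weights contribute at most
\[
\exp\bigl(\sigma\varsigma(t-t')-\tfrac12\sigma c_0a(t-t')^2\bigr).
\]
This is at most $1$ if $\varsigma(t-t')\le0$, and at most $e^{\varsigma^2/(2c_0a)}$ otherwise. For real $z_1,z_2$ we have $|\mathsf e(z_1+iz_2)|\le e^{z_2^2-\min(z_1,0)^2}$, and $1-\mathsf e(z)=\mathsf e(-z)$. So the first factor of $E_n$ cancels this growth, which proves \eqref{En}.

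We now estimate the weighted norm $N_{mn}$ of $E_n$ from $Y(t')+J_n$ to $Y(t)+J_m$. Put $d=|\sigma_m-\sigma_n|/h$. Since $0\le\Lambda''\le\eps_1a$,
\[
\Lambda(x_m)-\Lambda(x_n)-\sigma_m(x_m-x_n)\le-\frac{d^2}{2\eps_1}.
\]
For $m\ge1$ we use \eqref{En} with $\sigma=\sigma_m+\eps_1h\operatorname{sgn}(m-n)\in[0,1]$, and obtain
\[
\log N_{mn}\le-\frac{d^2}{2\eps_1}-\eps_1|m-n|+C(1+d^2),
\]
with $C$ independent of $\eps_1$. For $m=0$ we use $\sigma=0$, and obtain $\log N_{0n}\le-\Lambda(x_n)+C(1+d^2)$. Here $\Lambda(x_n)\ge\max(d^2/2\eps_1,\eps_1n/2)$.

For small $\eps_1$ it follows that $N_{mn}\le Ce^{-\eps_1|m-n|/4}$. Schur's test gives the weighted $L^2$ bound, and derivatives commute with $E_n$. The $L^4_tW^{3,\infty}$ bound then follows from the Strichartz estimate, since $\Lambda\ge0$.
\end{proof}

\subsection{Removal of the error}

\begin{proposition}\label{prop:approx}
For small $a$ there is $U\in C([0,T],H^4)\cap C^1([0,T],H^2)$ such that
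\[
\sup_t\|U-W\|_{H^4}\le Ca^{1/3},\qquad\sup_t\|\cR(U)\|_{H^1}\le Ce^{-c/a}.
\]
\end{proposition}

\begin{proof}
We avoid the loss of derivatives by the gauge method of \cite{HO92,Oz96}.

\smallskip\noindent\textbf{Step 1.}
For a function $u$ let $\tilde u=e^{i\Theta}u$, where $\Theta_x=\frac12|u|^2$. We normalize $\Theta$ by $\Theta(0,X(0))=0$ and by requiring that $\Theta_t+\im(\bar uu_x)+\frac14|u|^4$ vanish at $x=X(t)$. The $x$-derivative of this expression is $\im(\bar u\cR(u))$. A direct computation gives
\begin{equation}\label{gauge}
\begin{split}
\tilde\cR(\tilde u)&:=i\tilde u_t+\tilde u_{xx}-i\tilde u^2\del_x\overline{\tilde u}+(\tfrac12+b)|\tilde u|^4\tilde u\\
&\phantom{:}=e^{i\Theta}\Bigl(\cR(u)-u\int_{X(t)}^x\im(\bar u\cR(u))\Bigr).
\end{split}
\end{equation}
The transformation and the relation \eqref{gauge} are invertible, because $|\tilde u|=|u|$ and $\im(\overline{\tilde u}\tilde\cR(\tilde u))=\im(\bar u\cR(u))$. By \eqref{gauge}, we have $\tilde\cR(\tilde W)=\tilde f_0+\tilde f_1+\tilde f_2$, with the same bounds and support properties as in \eqref{W}.

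Put $\mathcal F(\varphi)=(1+\del_x)\varphi-\frac i2|\varphi|^2\varphi$. For every $\varphi$,
\begin{equation}\label{HO}
(i\del_t+\del_x^2)\mathcal F(\varphi)=\mathcal H(\varphi)+\mathcal M_\varphi\tilde\cR(\varphi),
\end{equation}
where $\mathcal M_\varphi g=(1+\del_x)g-i|\varphi|^2g+\frac i2\varphi^2\bar g$. The terms $\varphi^2\bar\varphi_{xx}$ cancel. Hence $\mathcal H(\varphi)$ is a polynomial in $\varphi$, $\varphi_x$ and their conjugates, with all terms of degree at least three.

\smallskip\noindent\textbf{Step 2.}
Let $W_1$ be $\tilde W$ multiplied by a smooth function of $q$ which equals one for $q\ge1+\eps/2$ and zero for $q\le1+\eps/4$. Put $g_1=\tilde\cR(W_1)-\tilde f_1$. By Proposition \ref{prop:profile},
\[
\|W_1\|_{W^{4,\infty}}+\|g_1\|_{W^{3,\infty}}\le Ca^{5/8}.
\]
We use Lemma \ref{lem:carleman} with $Y=(1+\eps)X$. Then $\ddot Y\ge2a$, and the weight equals one on the support of $\tilde f_1$.

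Let $\|z\|_*\le Ba^{1/3}$. At each time the equation $\mathcal F(W_1+r)-\mathcal F(W_1)=z$ has a unique small solution $r=r(z)$, by contraction. Indeed, $(1+\del_x)^{-1}$ has the kernel $e^{-x}\mathbf 1_{x>0}$, and $|\Lambda'|\le1/2$. The map $z\mapsto r$ is Lipschitz from $H^3_\Lambda$ to $H^4_\Lambda$ and from $W^{3,\infty}$ to $W^{4,\infty}$. Consider the equation
\[
z=\mathcal G\bigl[\mathcal H(W_1+r)-\mathcal H(W_1)+(\mathcal M_{W_1+r}-\mathcal M_{W_1})g_1-\mathcal M_{W_1}\tilde f_1\bigr].
\]
The last term contributes at most $Ca^{1/3}$ to the norm $\|\cdot\|_*$. The other terms vanish at $z=0$. By H\"older's inequality in time, their Lipschitz constant is at most
\[
C\bigl(Ta^{5/4}+T^{1/2}B^2a^{2/3}\bigr)=o(1).
\]
So there is a fixed point when $B$ is large. Let $r_1=r(z)$. By \eqref{HO},
\[
\mathcal M_{W_1+r_1}\bigl(\tilde\cR(W_1+r_1)-g_1\bigr)=0 .
\]
The operator $\mathcal M_\varphi$ is injective on $L^2$ when $\|\varphi\|_{L^\infty}$ is small. Hence
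\begin{equation}\label{r1}
\tilde\cR(W_1+r_1)-\tilde\cR(W_1)=-\tilde f_1 .
\end{equation}
We have $\|r_1\|_{H^4_\Lambda}\le Ca^{1/3}$. On $\{q\le1+\eps/2\}$ we have $x-Y\ge c/a$, hence $\Lambda\ge c/a$, and $r_1$ is negligible there in $H^4$.

\smallskip\noindent\textbf{Step 3.}
The curve $x=-\eps X(t)$ is concave, and $\tilde f_2$ is supported on its right. Using the mirror image of Lemma \ref{lem:carleman}, we obtain in the same way $W_2$ and $r_2$ which satisfy \eqref{r1} with $\tilde f_2$. Here $W_2=\tilde W$ for $q\le-\eps/2$, and $r_2$ is negligible for $q\ge-\eps/2$.

By \eqref{r1}, $\tilde\cR(\tilde W+r_1+r_2)-\tilde f_0$ is a sum of nonlinear terms. Each of them contains either both $r_1$ and $r_2$, or both $r_i$ and $\tilde W-W_i$. So it is negligible in $H^1$. We define $U$ by $\tilde U=\tilde W+r_1+r_2$. The phases $\Theta$ of $U$ and $W$ differ negligibly at $x=X(t)$, hence by $O(a^{1/3})$ everywhere. Both claims now follow, the second one from \eqref{gauge}.
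\end{proof}

\section{Proofs of the main results}\label{sec:proof}

We first record the coercivity of $L=S''_{\omega,2}(\phi)$. By \cite[Proposition 1.2]{FH22}, $L$ has exactly one negative eigenvalue, its kernel is spanned by $Z_1=i\phi$ and $Z_2=\phi'$, and it is coercive in $H^1$ on the remaining spectral subspace. Differentiating the solitons along the scaling, we find for $\phi_1=\frac12\phi+y\phi'$ that
\[
L\phi_1=-2\omega\phi-2i\phi'\in i\ker L,\qquad\br{L\phi_1,\phi_1}=-P(\phi)<0 .
\]
Hence $L$ is coercive modulo its kernel on $\{\eta:(\eta,L\phi_1)=0\}$. Let $\eta^\perp$ be the part of $\eta$ which is $L^2$-orthogonal to $\ker L$. Since $(Z_j,iZ_k)=0$, we obtain for large $C_0$
\begin{equation}\label{coer}
\tfrac12\br{L\eta,\eta}+C_0\sum_k(\eta,iZ_k)^2\asymp\|\eta^\perp\|_{H^1}^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:precise}]
Let $U$ be given by Proposition \ref{prop:approx}, and put $R=\cR(U)$. Set
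\[
\phi_t=\lambda^{1/2}e^{i\omega\tau+iy}Q(y),\qquad S_t=S_{\omega\lambda^2,2\lambda},\qquad\mathcal D=\del_t+2\lambda\del_x-i\omega\lambda^2 .
\]
Then $S_t'(\phi_t)=0$, and \eqref{coer} holds uniformly in $t$ for $L_t=S_t''(\phi_t)$, with $Z_1=i\phi_t$ and $Z_2=\del_x\phi_t$. Also $\|\mathcal DZ_k\|_{L^2}=O(a)$. By Propositions \ref{prop:profile} and \ref{prop:approx}, $U$ is bounded in $H^4$ and $U-\phi_t\to0$ in $L^\infty$. By interpolation,
\begin{equation}\label{small}
\|U-\phi_t\|_{W^{2,\infty}}+\|S_t'(U)\|_{L^\infty}=o(1)
\end{equation}
as $a\downarrow0$, uniformly on $[0,T]$.

Let $u$ solve \eqref{eq} with $u(0)=U(0)$, and let $\eta=u-U$. We work on the maximal subinterval of $[0,T]$ on which $u$ exists and $\|\eta\|_{H^1}\le a$. We have
\[
i\mathcal Du=S_t'(u),\qquad i\mathcal DU=S_t'(U)+R .
\]
By \eqref{small}, $\|i\mathcal D\eta-L_t\eta+R\|_{L^2}=o(1)\|\eta\|_{H^1}$. Put $\alpha_k=(\eta,Z_k)$ and $\beta_k=(\eta,iZ_k)$. Since $L_tZ_k=0$,
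\begin{equation}\label{ab}
\begin{split}
|\dot\beta|&\le o(1)\|\eta\|_{H^1}+C\|R\|_{H^1},\\
|\dot\alpha|&\le C\|\eta^\perp\|_{H^1}+o(1)\|\eta\|_{H^1}+C\|R\|_{H^1}.
\end{split}
\end{equation}

Next, consider the relative action
\[
\mathcal E=S_t(u)-S_t(U)-\br{S_t'(U),\eta}=\tfrac12\br{L_t\eta,\eta}+o(1)\|\eta\|_{H^1}^2 .
\]
We use the conservation laws for $u$, and the invariance of $S_t$ under translations and phase rotations, to compute
\[
\dot{\mathcal E}=(\del_tS_t)(\eta)-\br{iS_t'(U),\,S_t'(u)-S_t'(U)-S_t''(U)\eta}+\br{S_t''(U)\eta,iR}.
\]
Here $\del_tS_t$ is a quadratic form of size $O(a)$. The second entry of the middle term has $L^1$-norm at most $C\|\eta\|_{H^1}^2$. So \eqref{small} gives
\begin{equation}\label{Edot}
|\dot{\mathcal E}|\le o(1)\|\eta\|_{H^1}^2+C\|R\|_{H^1}\|\eta\|_{H^1}.
\end{equation}

Fix a small $\vartheta>0$, and put $\mathcal V=\mathcal E+C_0|\beta|^2+\vartheta^2|\alpha|^2$. For $a$ small in terms of $\vartheta$, \eqref{coer} shows that $\mathcal V\asymp\|\eta^\perp\|_{H^1}^2+\vartheta^2|\alpha|^2$. From \eqref{ab} and \eqref{Edot} we obtain
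\[
\dot{\mathcal V}\le C\vartheta\mathcal V+C_\vartheta e^{-2c/a},
\]
with $c$ and $C$ independent of $\vartheta$. Choose $\vartheta$ with $C\vartheta\le c$. Since $\mathcal V(0)=0$ and $T\le1/a$, the norm $\|\eta\|_{H^1}$ is negligible. By the continuation criterion, $u_a:=u$ exists on all of $[0,T]$, and $\sup_t\|u_a-W\|_{H^1}\to0$.

Let $\Psi_a=e^{-iay^2/4}\chi\Psi$, extended by zero. It does not depend on $K$. By Lemma \ref{lem:cloud} and Proposition \ref{prop:profile}, $\|\Psi_a\|_{L^2}^2\to A$ and $\|\Psi_a'\|_{L^2}\to0$. The tails added in the definition of $W$ are $O(a^{1/8})$ in $H^1$. Finally, $e^{iy}Q$ is a translate of $\phi$ up to a constant phase. The asserted asymptotics follow from Proposition \ref{prop:profile} (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By scaling,
\[
M(\phi)+P(\phi)=M(\phi_{1,2s})+s^{-1}P(\phi_{1,2s})\to M^*(b)\quad\text{as }s\uparrow\bar s .
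\]
Choose $s$ as in Theorem \ref{thm:precise} such that this number is less than $m$. Apply that theorem with $K=n$, and with $a=a_n\to0$ so small that the error is at most $1/n$. Call the solution $u_n$ and the final time $T_n$.

The data $u_n(0)$ are bounded in $H^1$. Since $\|\Psi_{a_n}\|_{L^\infty}\to0$, we have $M(u_n)\to M(\phi)+P(\phi)$. At time $T_n$, the frequencies $|\xi|\le R$ correspond to $|\xi|\le R/n$ in the variable $y$. The mass of $\phi$ at these frequencies tends to zero. For $n\ge2R$, the mass of $e^{iy}\Psi_{a_n}$ there is at most $4\|\Psi_{a_n}'\|_{L^2}^2$, which also tends to zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The case $b\le-3/16$ is \cite[Proposition 3.4]{H21}. The case $b=0$ follows from \cite[Corollary 1.3]{HKV23} by the gauge transformation and density. In the other cases, Theorem \ref{thm:main} gives $m_{\rm u}\le M^*$.

The reverse inequality is contained in \cite{H21}; we only check the uniformity. Let $M(u_0)\le m<M^*$ and $c=2\bar s\sqrt\omega$. The gauge transform of $u_0$ lies in the potential well of \cite[Theorem 1.7]{H21} as soon as
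\[
E(u_0)+\tfrac c2P(u_0)<\tfrac\omega2(M^*-m)\qquad\text{and}\qquad\tfrac{3\gamma}{16}\|u_0\|_{L^\infty}^2\le\tfrac c2 .
\]
Both conditions hold for some $\omega$ depending only on $m$ and on a bound for $\|u_0\|_{H^1}$. The estimate (1.19) of that theorem then gives \eqref{apriori}.
\end{proof}

\end{document}
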